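\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{fact}[proposition]{Fact}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\slope}{sl}
\DeclareMathOperator{\Frob}{Frob}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Lb}{\overline{L}}
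\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Hb}{\mathbf{H}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\db}{\bar\delta}

\title{Fields with the absolute Galois group of a higher-dimensional function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the fields which have the same absolute Galois group as a given finitely generated field $K$ of transcendence degree at least two. Up to perfect closure, they are the henselian defectless fields with divisible value group and residue field $K$. This follows from a theorem on embeddings of absolute Galois groups, which also shows that function fields in at least two variables over arbitrary constant fields are absolutely anabelian.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1927, {\sc Artin-Schreier} described all fields which share their absolute Galois group with $\mathbb R$: they are the real closed fields. The same question makes sense for any other field. Following {\sc Efrat} \cite[\S7.0]{Efr00}, one fixes a familiar field $K$ and asks what can be said about a \emph{completely arbitrary} field $L$ with $G_L\cong G_K$. For $p$-adic fields $K$, the answer was found by {\sc Efrat} \cite{Efr95} and {\sc Koenigsmann} \cite{Koe95}, building on work of {\sc Neukirch} and {\sc Pop}; see \cite{GKS26} for a recent account.

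The first open case singled out in \cite{Efr00} is that of finitely generated fields. For infinite finitely generated $K$, the theorems of {\sc Neukirch}, {\sc Uchida} and {\sc Pop} (see \cite{Pop94}, \cite{Sza04}) show that the perfect closures $K^i$ and $L^i$ are isomorphic, but only if $L$ is assumed to be finitely generated too. Some assumption is needed, since the field of Hahn series $K^i((\Q))$ also has absolute Galois group $G_K$. One expects such valued fields to be the only further examples; for $K=\Q$, this conjecture is usually attributed to {\sc Koenigsmann}. As far as we know, the expectation has not been confirmed for any infinite finitely generated field.

In this paper we confirm it in transcendence degree at least two. Call a valuation on a perfect field {\bf divisible-tame} if it is henselian and defectless and its value group is divisible. The trivial valuation and valuations of mixed characteristic are allowed. Such a field has the same absolute Galois group as its residue field.

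\vskip 5pt
\noindent{\bf Main Theorem:}
{\em Let $K$ be a finitely generated field of transcendence degree $\geq 2$ over its prime field, and let $L$ be any field. Then $G_L\cong G_K$ if and only if $L^i$ has a divisible-tame valuation whose residue field is isomorphic to $K^i$.}
\vskip 5pt

\begin{example}
A field $L$ has the absolute Galois group of $\Q(x,y)$ if and only if it has a henselian valuation with divisible value group and residue field $\Q(x,y)$. In particular, $\Q(x,y)$ is the only field with this Galois group which has no non-trivial henselian valuation.
\end{example}

Our method needs two variables. It says nothing about global fields or about function fields of curves over number fields.

\subsection{Embeddings of Absolute Galois Groups}

We write $G_K=\Aut(\Kb|K)$, where $\Kb$ is an algebraic closure. We let $\Frob$ denote the Frobenius automorphism of $\Kb$, or the identity in characteristic zero. A {\bf higher-dimensional function field} is a field which is finitely generated of transcendence degree $\geq2$ over some subfield. Nothing is assumed about that subfield.

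Let $\Phi:G_K\to G_L$ be a continuous homomorphism. A place $\pi:\Lb\to\Kb\cup\{\infty\}$ is called {\bf $\Phi$-equivariant} if $\pi(\Phi(g)m)=g\pi(m)$ for all $g\in G_K$ and $m\in\Lb$. Places need not be surjective, and field embeddings count as places.

\begin{maintheorem}\label{thm:A}
Let $K$ be a higher-dimensional function field, let $L$ be any field, and let $\Phi:G_K\to G_L$ be a continuous injective homomorphism. Then there is a $\Phi$-equivariant place $\Lb\to\Kb\cup\{\infty\}$. It is unique up to composition with an integral power of $\Frob$.
\end{maintheorem}

\subsection{The Galois Characterization}

The Main Theorem is a special case of part (2) below, and part (3) shows that the hypothesis of (2) is sharp.

\begin{maintheorem}\label{thm:B}
Let $K$ be a higher-dimensional function field. Then the following hold:
\begin{enumerate}
\item If $L$ is any field with $G_L\cong G_K$, then $L^i$ has a divisible-tame valuation whose residue field is isomorphic to a subfield $K_1\subset K^i$ for which the restriction $G_K\to G_{K_1}$ is an isomorphism.
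\item If $K$ has finite transcendence degree over its prime field, then $K_1=K^i$. Thus $G_L\cong G_K$ if and only if $L^i$ has a divisible-tame valuation with residue field isomorphic to $K^i$.
\item If $K$ has infinite transcendence degree over its prime field, then $K^i$ has a perfect subfield $L$ with $G_L\cong G_K$ which has no divisible-tame valuation with residue field isomorphic to $K^i$.
\end{enumerate}
\end{maintheorem}

\subsection{Arbitrary Constant Fields}

When both fields are function fields, the valuation disappears.

\begin{maintheorem}\label{thm:C}
Let $K$ and $L$ be higher-dimensional function fields. Then every isomorphism $G_K\to G_L$ has the form $g\mapsto\sigma^{-1}g\sigma$ for an isomorphism $\sigma:\Lb\to\Kb$ with $\sigma(L^i)=K^i$. This $\sigma$ is unique up to an integral power of $\Frob$.
\end{maintheorem}

The isomorphism is not assumed to respect the Galois groups of the constant fields. Indeed, $\sigma$ need not respect the constant fields themselves.

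\subsection{Earlier Work}

Theorem \ref{thm:C} is due to {\sc Pop} for finitely generated fields, and {\sc Mochizuki} \cite{Moc99} proved a relative version over a fixed sub-$p$-adic field. Over algebraically closed constants, it belongs to the program of {\sc Bogomolov} \cite{Bog91}. That program was carried out over $\overline{\mathbb F}_p$ by {\sc Bogomolov-Tschinkel} \cite{BT08} and {\sc Pop} \cite{Pop12}, and {\sc Silberstein} \cite{Sil12} treated surfaces over $\overline\Q$. The recent preprints \cite{OAI26a}, \cite{OAI26b} treat all algebraically closed constants, using only abelian-by-central quotients. So Theorem \ref{thm:C} is not new for algebraically closed constants. In these results both fields are known to be function fields, and the constants are restricted. We remove both assumptions, at the price of using the full Galois group. None of these reconstruction theorems is used below.

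We rely on two substantial external results: the construction of valuations by {\sc Engler-Koenigsmann} \cite{EnK98}, and a density theorem of {\sc Esnault-Kerz} \cite{EsK21}. Several techniques are also borrowed. Lemma \ref{lem:fibres} adapts an argument of {\sc Totaro} \cite{Tot00}; see also \cite{BPS16}. Recovering addition from multiplicative relations among one-dimensional subfields goes back to \cite{BT09} and \cite{CP21}, and the link between algebraic dependence and valuations is studied in \cite{BRT19}. Our mobile elements play the role of the strongly-general elements of {\sc Topaz} \cite[\S9]{Top18}. As there, their ramification is visible modulo $\ell$, they generate the relevant multiplicative group, and quotients of two of them are used to synchronize scalars.

\subsection{A Guide Through the Paper}

In \S\ref{sec:notation} we fix notation and summarize the argument. In \S\ref{sec:local} we construct valuations of $\Lb$ and prove an approximation lemma for them. Section \ref{sec:surfaces} contains three lemmas on algebraic surfaces. The central step is \S\ref{sec:mobile}, which attaches a one-dimensional subfield of $\Kb$ to each sufficiently ramified element of $\Lb$. Theorem \ref{thm:A} is proved in \S\ref{sec:main}, and Theorems \ref{thm:B} and \ref{thm:C} are deduced from it in \S\ref{sec:final}.

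\section{Notation and a Summary}\label{sec:notation}

Until the end of \S\ref{sec:main}, we fix $K$, $L$ and $\Phi$ as in Theorem \ref{thm:A}. We drop $\Phi$ from the notation, so that $G_K$ acts faithfully on both $\Kb$ and $\Lb$. After adjoining part of a transcendence base to the constant field, we may assume that $K$ has transcendence degree exactly $2$ over it. Let $k\subset\Kb$ be the algebraic closure of the constant field. We also fix an odd prime $\ell$ which is invertible in both $K$ and $L$. Homomorphisms and cohomology of profinite groups are continuous.

\subsection{An Auxiliary Curve}\label{sub:curve}

Let $Y$ be the smooth projective curve over $\Z[1/\ell]$ with affine equation
\[ \eta^\ell=\xi(1-\xi). \]
It has genus $(\ell-1)/2$, and one section $P_a$ above each of $\xi=a\in\{0,1,\infty\}$. One has $\dv\xi=\ell(P_0-P_\infty)$ and $\dv(1-\xi)=\ell(P_1-P_\infty)$. Its Jacobian $J$ is an abelian scheme over $\Z[1/\ell]$.

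Let $G\subset G_K$ be the subgroup acting trivially on $k$ and on $J[\ell](\Lb)$. It is closed and normal in $G_K$, and open in $G_{Kk}$. By the Weil pairing, it fixes $\mu_\ell\subset\Lb$.

\subsection{Levels, Divisors and Curve Fields}

For an open subgroup $U\subset G$, let $F_U$ be its fixed field in the separable closure of $Kk$, and let $M_U$ be its fixed field in $\Lb$. Then $U$ is the absolute Galois group of both fields. The field $F_U$ is the function field of a surface over $k$, so $U$ has $\ell$-cohomological dimension $2$. By a {\bf model} of $F_U$ we mean a smooth projective one. A {\bf level} is an open normal subgroup of $G$.

Let $\Vc$ be the set of valuations of $\Kb$ which are trivial on $k$ and whose residue field has transcendence degree $1$ over $k$. The restriction of $v\in\Vc$ to $F_U$ comes from a prime divisor on some model. We write $D_v\subset G$ for its decomposition group.

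A {\bf curve field} is an algebraically closed field $k\subset E\subset\Kb$ of transcendence degree $1$ over $k$. We call $v\in\Vc$ {\bf horizontal} for $E$ if it is trivial on $E$. A property holds for {\bf almost all} $v$ if it holds for every $v$ which is horizontal for all members of some finite set of curve fields. Taking ample curves on a suitable model, one sees that such $v$ have infinitely many different restrictions to $F_U$.

\subsection{Summary of the Proof}

Kummer theory attaches to each $m\in\Lb^\times$ an $\ell$-adic divisor $\delta(m)$ indexed by $\Vc$. A priori it has infinite support on every model, and its coefficients are arbitrary $\ell$-adic numbers. We control it in three steps:
\begin{enumerate}
\item An element $u\in\Lb$ gives a point of $Y$, and hence a Kummer class with values in the Tate module of $J$. This class is unramified on a surface over $k$, and it vanishes along the support of $\delta(u)$ and $\delta(1-u)$. A Lefschetz theorem then forces this support into the fibres of a pencil.
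\item Comparing the pencils of $x$, $y$ and $x/y$ shows that, up to one global scalar, $\delta(u)$ is the divisor of a function $f(u)$.
\item The functions $f(u)$ and $f(1-u)$ trace out a curve in $\mathbb G_m^2$. The logarithmic slope of this curve is the value at $u$ of the required place.
\end{enumerate}

\section{The Local Theory}\label{sec:local}

In this section we attach a valuation of $\Lb$ to each $v\in\Vc$. We use standard ramification theory \cite[Ch.~5]{EP05}. In particular, suppose that a valuation $w$ of a field $M$ has residue characteristic $\neq\ell$. Then the Sylow $\ell$-subgroups of its inertia group are isomorphic to $\Z_\ell^r$ with $r=\dim wM/\ell$, and the decomposition group acts on tame inertia through the cyclotomic character.

\subsection{Valuations of $\Lb$}

\begin{fact}[\cite{EnK98}]\label{fact:EK}
Let $N$ be a field of characteristic $\neq\ell$. Suppose that $G_N$ is a pro-$\ell$ group which is not procyclic and which has a non-trivial abelian closed normal subgroup. Then $N$ has a henselian valuation whose residue characteristic is not $\ell$ and whose value group is not $\ell$-divisible.
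\end{fact}

For each $v\in\Vc$, choose a Sylow $\ell$-subgroup $S_v$ of $D_v$, and let $I_v$ be its intersection with the inertia group of $v$. Then $I_v\cong\Z_\ell$ is central in $S_v$. The quotient $S_v/I_v$ is a Sylow subgroup of the absolute Galois group of a curve over $k$, so it is a non-abelian free pro-$\ell$ group. Hence every abelian closed normal subgroup of $S_v$ lies in $I_v$.

\begin{proposition}\label{prop:local}
For each $v\in\Vc$ there is a valuation $w_v$ of $\Lb$, of residue characteristic $\neq\ell$, such that the following hold:
\begin{enumerate}
\item The group $S_v$ fixes $w_v$, and its intersection with the inertia group of $w_v$ is $I_v$.
\item For every level $U$, one has $w_vM_U/\ell\cong\Z/\ell$, and $w_vM_U$ has no non-trivial $\ell$-divisible convex subgroup.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Fact \ref{fact:EK} to $N=\Lb^{S_v}$. Coarsen the resulting valuation by the largest $\ell$-divisible convex subgroup of its value group, and let $w_v$ be the prolongation to $\Lb$. The inertia group $I\subset S_v$ is non-trivial, abelian and normal, so $I\subset I_v$. The quotient $S_v/I$ is a pro-$\ell$ absolute Galois group, hence torsion-free. Thus $I=I_v$, which proves (1).

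If $\Gamma\subset\Gamma'$ are torsion-free groups with torsion quotient, then $\dim\Gamma'/\ell\leq\dim\Gamma/\ell$, with equality when the index is finite. Apply this to corresponding convex subgroups for the extensions $N|M_G$ and $M_U|M_G$. It follows that $w_vM_U$ has no non-trivial $\ell$-divisible convex subgroup, and that $r=\dim w_vM_U/\ell\geq1$ is independent of $U$.

Let $S'\supset S_v$ be a Sylow $\ell$-subgroup of the decomposition group of $w_v$ in $G$, with inertia subgroup $I'\cong\Z_\ell^r$. As before, $S'/I'$ is torsion-free. So $I'$ and an element of $S_v\smallsetminus I_v$ generate an extension of $\Z_\ell$ by $\Z_\ell^r$. This subgroup of $G$ has cohomological dimension $r+1$, whence $r=1$.
\end{proof}

We fix one such $w_v$ for each $v$.

\begin{corollary}
The group $G$ acts trivially on $\mu_{\ell^\infty}\subset\Lb$.
\end{corollary}

\begin{proof}
The action is given by a character $G\to1+\ell\Z_\ell$. It kills $S_v$, because $S_v$ acts on its central subgroup $I_v$ through this character. So it kills every $D_v$. If it were non-trivial, then $F_G$ would have a cyclic extension of degree $\ell$ in which all prime divisors split. But a general hyperplane section of a model has irreducible preimage in that extension, by Bertini's theorem.
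\end{proof}

\subsection{Kummer Theory}

Fix identifications $\Z_\ell(1)\cong\Z_\ell$ in $\Kb$ and in $\Lb$. For $U\subset G$ open, the $\ell$-adic completions of $F_U^\times$ and of $M_U^\times$ are then both identified with $\Hom(U,\Z_\ell)$. We obtain Kummer maps
\[ \kappa_K:\Kb^\times\to\Hb,\qquad \kappa:\Lb^\times\to\Hb,\qquad\text{where }\Hb:=\varinjlim_U\Hom(U,\Q_\ell). \]
Each $v\in\Vc$ extends by continuity to a linear map $\Hb\to v\Kb\otimes\Q_\ell$. One has $v(h)=0$ if and only if $h$ vanishes on an open subgroup of $I_v$. Put $\dv h=(v(h))_{v\in\Vc}$. For $a\in\Kb^\times$ we write $\dv a=\dv\kappa_K(a)=(v(a))_v$; this is injective on the $\Q$-vector space $\Kb^\times/k^\times$. For $m\in\Lb^\times$, put
\[ \delta(m):=\dv\kappa(m)=(\delta_v(m))_{v\in\Vc}. \]

Let $U$ be a level. An element $m\in M_U^\times$ also defines a class in $F_U^\times/\ell$. We write $\db_v^U(m)\in\Z/\ell$ for its normalized valuation at $v$. Since $I_v$ lies in the inertia group of $w_v$, we have
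\begin{equation}\label{eq:unit}
w_v(m)=0\ \Longrightarrow\ \delta_v(m)=0\ \text{ and }\ \db_v^U(m)=0.
\end{equation}
By Proposition \ref{prop:local}(2), the surjection $\db_v^U$ therefore induces an isomorphism $w_vM_U/\ell\cong\Z/\ell$.

For $h\in\Hom(U,\Q_\ell)$ and a model $X$ of $F_U$, let $\dv_Xh$ denote the corresponding formal $\Q_\ell$-combination of the prime divisors of $X$.

\begin{fact}\label{fact:div}
If $\dv_Xh$ has finite support, then it is numerically trivial. If $\dv_Xh=0$, then $\dv h=0$.
\end{fact}

\begin{proof}
We may assume that $h$ has values in $\Z_\ell$. Then $\dv_Xh$ is congruent to a principal divisor modulo each $\ell^n$, which gives the first claim. If $\dv_Xh=0$, then $h$ factors through $\pi_1(X)$ by purity of the branch locus, which gives the second.
\end{proof}

\subsection{Approximation}

The valuations $w_v$ need not be independent. The following substitute is enough. The group $\GL_2$ acts by fractional-linear transformations.

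\begin{lemma}\label{lem:approx}
Let $U$ be a level, and let $v_1,\ldots,v_n\in\Vc$ have distinct restrictions to $F_U$. Let $\Oc_i$ be the valuation ring of $w_i:=w_{v_i}$ in $M_U$. Given $g_i\in\GL_2(\Oc_i)$ and $e_i\in(\Z/\ell)^\times$, there is $y\in\Pp^1(M_U)$ such that, for all $i$,
\[ g_iy\in M_U^\times,\qquad w_i(g_iy)>0,\qquad\db^U_{v_i}(g_iy)=e_i. \]
\end{lemma}

\begin{proof}
A non-trivial convex subgroup of $w_iM_U$ is pure and not $\ell$-divisible, so it surjects onto $w_iM_U/\ell$. Hence every proper coarsening of $w_i|_{M_U}$ has $\ell$-divisible value group. Also $\Oc_i\neq\Oc_j$ for $i\neq j$, because $\db^U_{v_i}$ and $\db^U_{v_j}$ have different kernels. Thus the $\Oc_i$ are pairwise incomparable. Consequently $R=\bigcap_i\Oc_i$ is semi-local, and the $\Oc_i$ are its localizations at its $n$ maximal ideals \cite[\S3.2]{EP05}.

Choose non-zero $s_i\in R$ with $w_i(s_i)>0$ and $w_j(s_i)=0$ for $j\neq i$. By the first sentence of the proof, there are $t_i\in M_U^\times$ and $N\geq1$ with $0<w_i(t_i)<Nw_i(s_i)$ and $\db^U_{v_i}(t_i)=e_i$. The ideals $s_i^NR$ are pairwise comaximal, and $R/s_i^N=\Oc_i/s_i^N$. So some vector $(a,b)\in R^2$ is congruent to $g_i^{-1}(t_i,1)$ modulo $s_i^N\Oc_i$ for every $i$. For $y=(a:b)$, we get $w_i(g_iy)=w_i(t_i)$.
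\end{proof}

\section{Divisors on Surfaces}\label{sec:surfaces}

The three lemmas of this section do not involve $L$.

\subsection{A Lefschetz Theorem}

\begin{fact}[{\cite[Theorem 3.4 and Lemma 3.1]{EsK21}}]\label{fact:EsK}
Let $A$ be a free $\Z_\ell$-module of finite rank. Give $\Hom(A,\Qlb^\times)$ its Zariski topology as the maximal spectrum of $\Z_\ell[[A]]\otimes\Qlb$. Let $\sigma\in\Aut(A)$ be semisimple on $A\otimes\Q_\ell$, and suppose that its eigenvalues all have the same absolute value, different from $1$, under some embedding $\Qlb\hookrightarrow\mathbb C$. Then the characters of finite order are dense in every closed subset $\Sigma$ with $\sigma\Sigma=\Sigma$.
\end{fact}

The next proof follows the strategy used in \cite{EsK21} for the Hard Lefschetz theorem.

\begin{lemma}\label{lem:lefschetz}
Let $X$ be a smooth projective surface over $k$. Let $C_i\to X$ be finitely many non-constant morphisms from smooth projective curves, such that some integral combination of their image cycles has positive self-intersection. Let $\chi:\pi_1(X)\to\Qlb^\times$ be a character whose image is a torsion-free pro-$\ell$ group. Then the map
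\[ H^1(\pi_1(X),\chi)\to\bigoplus_iH^1(\pi_1(C_i),\chi) \]
is injective.
\end{lemma}

\begin{proof}
A cocycle amounts to an affine representation, and the image of this representation is pro-$\ell$. So we may replace the fundamental groups by their maximal pro-$\ell$ quotients $\Pi$ and $\Pi_i$. Spread out the situation over a finitely generated $\Z[1/\ell]$-algebra and specialize to a closed point. This preserves intersection numbers, and it preserves the maps $\Pi_i\to\Pi$ up to conjugation \cite[X.3.9]{SGA1}. We may thus assume that $k=\overline{\mathbb F}_q$ and that everything is defined over $\mathbb F_q$.

Put $A=\Pi^{\rm ab}/\text{torsion}=T_\ell\Alb X$. Let $\Sigma\subset\Hom(A,\Qlb^\times)$ be the set of characters for which injectivity fails. It is stable under Frobenius, and we must show that it is empty.

We claim that $\Sigma$ is constructible. Choose finitely many topological generators $\gamma_j$ of $\Pi$. By Fox calculus, the value of a cocycle $z$ on a pro-$\ell$ word in the $\gamma_j$ is $\sum_j\chi(a_j)z(\gamma_j)$, where the $a_j\in\Z_\ell[[A]]$ depend only on the word. The cocycles of $\Pi$ are cut out by the equations coming from relations, and finitely many of these suffice because $\Z_\ell[[A]]$ is noetherian. Being a coboundary on $\Pi_i$ means that there is $b_i$ with $z(\gamma)=(\chi(\gamma)-1)b_i$ for finitely many generators $\gamma$ of $\Pi_i$. So the dimension of the kernel in question is determined by the ranks at $\chi$ of finitely many matrices over $\Z_\ell[[A]]$. This proves the claim.

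Suppose that $\Sigma\neq\varnothing$. By Weil's theorems, Fact \ref{fact:EsK} applies to the closure of $\Sigma$, so $\Sigma$ contains a character of finite order. Pass to the \'etale cover $X'\to X$ defined by this character. We obtain a non-zero class in $H^1(X',\Qlb)$ which vanishes on every component of every $C_i\times_XX'$. The Jacobians of these components therefore generate a proper abelian subvariety $B\subset\Alb X'$. The non-constant morphism $X'\to(\Alb X')/B$ contracts the images of all these components. The pull-back of an ample divisor is then nef, numerically non-zero, and orthogonal to a divisor of positive self-intersection. This contradicts the Hodge index theorem.
\end{proof}

\subsection{Constructing Pencils}

\begin{lemma}\label{lem:fibres}
Let $\Sc$ be a set of prime divisors on a smooth projective surface $X$ over $k$. Suppose that the intersection form is negative semi-definite on the $\Q$-span of $\Sc$, and that the numerically trivial divisors in this span form a space of dimension $\geq2$. Then some morphism from $X$ onto a curve contracts every member of $\Sc$.
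\end{lemma}

\begin{proof}
Let $R$ be the space of divisors of square zero in the span. By semi-definiteness, $R$ is orthogonal to $\Sc$. Write $A\in R$ as a difference $A^+-A^-$ of effective divisors with no common component. All three terms of $(A^+)^2+(A^-)^2-2A^+A^-=0$ are non-positive, so $A^\pm\in R$. Likewise, the connected components of an effective member of $R$ lie in $R$.

Two connected effective members of $R$ are disjoint or have the same support, since each is orthogonal to the components of the other. In the second case they are proportional: subtracting a suitable multiple of one from the other leaves an effective member of $R$ with smaller support, which must be zero. So $R$ has a basis of pairwise disjoint effective divisors. The numerically trivial divisors form a proper subspace of $R$, hence this basis has at least three members $A_1,A_2,A_3$. They are numerically proportional by the Hodge index theorem. After scaling, we may assume that they are integral and algebraically equivalent.

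Let $B\subset\Alb X$ be generated by the Jacobians of the normalized components $\widetilde Z$ of $A_1$. Suppose that $B\neq\Alb X$, and let $H$ be the pull-back to $X$ of an ample divisor on $(\Alb X)/B$. It is nef and numerically non-zero, and $H\cdot A_1=0$. By the Hodge index theorem, $H^2=0$ and $H$ is numerically proportional to $A_1$. So the image of $X$ in $(\Alb X)/B$ is a curve, and $\Sc$ is contracted.

Suppose that $B=\Alb X$. By duality, $\Pic^0(X)\to\prod\Pic^0(\widetilde Z)$ has finite kernel. The class of $A_2-A_3$ lies in this kernel, so $nA_2$ and $nA_3$ are linearly equivalent for some $n\geq1$. They span a base-point-free pencil, which contracts $\Sc$.
\end{proof}

\subsection{Relations Among Three Pencils}

We say that $\dv h$ is {\bf vertical} for a curve field $E$ if $v(h)=0$ for all $v$ which are horizontal for $E$.

\begin{lemma}\label{lem:web}
Let $E_1,E_2,E_3$ be distinct curve fields. Then the following hold:
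\begin{enumerate}
\item If $h\in\Hb$ and $\dv h$ is vertical for both $E_1$ and $E_2$, then $\dv h=0$.
\item Suppose that $h_1+h_2+h_3=0$ in $\Hb$, and that $\dv h_i$ is non-zero and vertical for $E_i$ for each $i$. Then there are $\lambda\in\Q_\ell^\times$ and $a_i\in E_i^\times$ with $\dv h_i=\lambda\dv a_i$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a level $U$ on which the given classes are defined, and such that each $E_i\cap F_U$ is the function field of a smooth projective curve $C_i$. Choose a model $X$ of $F_U$ on which the maps $p_i:X\to C_i$ are morphisms. They have connected fibres. For $i\neq j$, the map $X\to C_i\times C_j$ is surjective and generically finite. So it contracts only finitely many curves, and every fibre of $p_i$ has a component which dominates $C_j$. We will use Zariski's lemma: a numerically trivial divisor with finite support in the fibres of $p_i$ is pulled back from $C_i$. This holds with coefficients in $\Q$, and hence in $\Q_\ell$.

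\emph{Proof of (1):} The divisor $\dv_Xh$ has finite support. By Fact \ref{fact:div} it is pulled back from $C_1$. It has no component dominating $C_2$, so it is zero. Now use Fact \ref{fact:div} again.

\emph{Proof of (2):} A component of one $\dv_Xh_i$ also occurs in another one. So all three have finite support, and $\dv_Xh_i$ is the pull-back of a $\Q_\ell$-divisor on $C_i$. Let $R$ be the $\Q$-vector space of triples $(A_i)$ of $\Q$-divisors on the $C_i$ with $\sum p_i^*A_i=0$. Our triple is a non-zero element of $R\otimes\Q_\ell$.

Let $(A_i)\in R$ with $A_1\neq0$. Choose a component $Z$ of $p_1^*A_1$ which dominates $C_2$. It must occur in $p_3^*A_3$, so $A_3\neq0$ and $p_3$ contracts $Z$. Restricting the relation to the normalization of $Z$, we find that $A_2$ is trivial in $\Pic(C_2)\otimes\Q$. By symmetry, in every non-zero element of $R$, each $A_i$ is non-zero and is a rational multiple of a principal divisor.

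If $\dim R\geq2$, we obtain rational maps $\gamma_i:C_i\dashrightarrow\mathbb G_m^2$ whose product is constant on $X$, and such that the two coordinates of each $\gamma_i$ are multiplicatively independent modulo $k^\times$. Let $\Gamma_i$ be the closure of the image of $\gamma_i$. As $X$ dominates $C_1\times C_2$, the product $\Gamma_1\Gamma_2$ lies in an irreducible curve. So all translates of $\Gamma_1$ by points of $\Gamma_2$ coincide, and $\Gamma_1$ is a coset of a one-dimensional subtorus. This contradicts the independence. Thus $\dim R=1$, which gives $\dv_Xh_i=\lambda\dv_Xa_i$. Fact \ref{fact:div}, applied to $h_i-\lambda\kappa_K(a_i)$, finishes the proof.
\end{proof}

\section{Mobile Elements}\label{sec:mobile}

We call $u\in\Lb\smallsetminus\{0,1\}$ {\bf mobile} if there is a level $U$ with $u\in M_U$ such that the two functions
\[ v\mapsto\db_v^U(u),\qquad v\mapsto\db_v^U(1-u) \]
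on $\Vc$ are linearly independent over $\Z/\ell$. In this case $\delta(u)$ and $\delta(1-u)$ are linearly independent over $\Q_\ell$. Mobility is preserved by the group $\mathfrak S$ of order six generated by $u\mapsto1-u$ and $u\mapsto1/u$.

At a given level $U$, say that $m\in M_U^\times$ has a {\bf visible zero} at $v$ if $w_v(m)>0$ and $\db_v^U(m)\neq0$. By \eqref{eq:unit}, if two of the elements $u$, $1-u$, $1/u$ have a visible zero, then $u$ is mobile.

\begin{proposition}\label{prop:pencil}
Let $u$ be mobile. Then there is a unique curve field $E_u$ such that $u$ and $1-u$ are $w_v$-units for every $v$ which is horizontal for $E_u$. In particular, $\delta(u)$ and $\delta(1-u)$ are vertical for $E_u=E_{1-u}$.
\end{proposition}

\begin{proof}
The last assertion follows from \eqref{eq:unit}, and uniqueness then follows from Lemma \ref{lem:web}(1). We prove existence.

Let $U$ be a level as in the definition of mobility. Choose $t\in\Lb$ with $t^\ell=u(1-u)$, and let $U'$ be its stabilizer in $U$. This is a normal subgroup of $U$. So $S_v\cap U'$ and $I_v\cap U'$ are Sylow subgroups of the decomposition and inertia groups of $v$ in $U'$. Let $X$ be a model of $F_{U'}$.

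The action of $\mu_\ell$ on $Y$ makes $T=T_\ell J(\Lb)$ a free module of rank one over $\Z_\ell[\zeta_\ell]$. The group $G$ acts on it by a character $\chi$ with values in $1+\ell\Z_\ell[\zeta_\ell]$, which is a torsion-free pro-$\ell$ group. Put $P=(u,t)\in Y(M_{U'})$ and $Q=[P-P_1]\in J(M_{U'})$. Let
\[ c\in H^1(U',T\otimes\Q_\ell) \]
be the Kummer class of $Q$.

\vskip 5pt
\noindent\emph{Step (1): Both $\chi$ and $c$ come from $\pi_1(X)$.}
Since $J$ is an abelian scheme over $\Z[1/\ell]$, there is a reduction map on $J(\Lb)$ at $w_v$, and its kernel is uniquely $\ell$-divisible. Hence $I_v$ acts trivially on $T$, and $I_v\cap U'$ fixes all $\ell^n$-division points of $Q$. The affine representation $U'\to T\rtimes\chi(G)$ defined by $Q$ has pro-$\ell$ image. It therefore kills the whole inertia group of every $v\in\Vc$. By purity, it factors through $\pi_1(X)$.

\vskip 5pt
\noindent\emph{Step (2): The class $c$ is non-zero.}
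The group $N=U\cap\ker\chi$ contains every $I_v\cap U$. So $u$ and $1-u$ remain independent modulo $\ell$-th powers in $\Lb^N$. Hence $u$ is not an $\ell$-th power in $M'=\Lb^N(t)$.

If $c=0$, then the Kummer homomorphism $N\cap U'\to T$ of $Q$ vanishes, so $Q\in\ell J(M')$. Since $\dv\xi=\ell(P_0-P_\infty)$, Weil reciprocity shows that evaluating $\xi$ on divisors defines a homomorphism $J(M')\to M'^\times/\ell$. It sends $Q$ to $\xi(P)/\xi(P_1)=u$. This is a contradiction.

\vskip 5pt
\noindent\emph{Step (3): Vanishing along divisors.}
Call $v\in\Vc$ \emph{cuspidal} if $w_v(u)\neq0$ or $w_v(1-u)\neq0$. Let $\Sc$ be the set of prime divisors of $X$ which are restrictions of cuspidal valuations.

If $v$ is cuspidal, then $P$ has the same reduction at $w_v$ as one of $P_0,P_1,P_\infty$. So $\ell Q$ lies in the kernel of reduction. Its $\ell^n$-division points inside that kernel are unique, and hence fixed by $S_v\cap U'$. Thus $c$ vanishes on $S_v\cap U'$. As this is a Sylow $\ell$-subgroup, $c$ vanishes on $D_v\cap U'$. If $v$ restricts to $Z\in\Sc$, this group surjects onto the fundamental group of the normalization $\widetilde Z$. So $c$ vanishes on $\pi_1(\widetilde Z)$ for all $Z\in\Sc$.

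\vskip 5pt
\noindent\emph{Step (4): The pencil.}
By Steps (1)--(3) and Lemma \ref{lem:lefschetz}, the intersection form is negative semi-definite on the span of $\Sc$. The numerically trivial divisors in this span form a space of dimension $\geq2$. This is clear if $\Sc$ is infinite. If $\Sc$ is finite, it holds because $\dv_X\kappa(u)$ and $\dv_X\kappa(1-u)$ are supported on $\Sc$ by \eqref{eq:unit}, and they are numerically trivial and independent by Fact \ref{fact:div}.

Lemma \ref{lem:fibres} now gives a morphism $X\to C$ onto a curve which contracts $\Sc$. Let $E_u$ be the algebraic closure of $k(C)$ in $\Kb$. If $v$ is horizontal for $E_u$, then its centre on $X$ is a curve dominating $C$. This curve is not in $\Sc$, so $v$ is not cuspidal.
\end{proof}

\section{The Main Proof}\label{sec:main}

We now prove Theorem \ref{thm:A}. We first construct the valuation ring of the place, and then its values.

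\subsection{The Valuation Ring}

Put
\[ \Oc=\{m\in\Lb: w_v(m)\geq0\text{ for almost all }v\},\qquad \mf=\{m\in\Lb: w_v(m)>0\text{ for all }v\}. \]

\begin{lemma}\label{lem:ring}
The ring $\Oc$ is a valuation ring of $\Lb$ with maximal ideal $\mf$. Its units are exactly the quotients of two mobile elements, and $\delta$ vanishes on $1+\mf$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:pencil}, mobile elements are units of $\Oc$. The last claim follows from \eqref{eq:unit}. So it suffices to show that if $m\in\Lb^\times$ and neither $m$ nor $1/m$ lies in $\mf$, then $m$ is a quotient of two mobile elements.

Choose a level $U$ with $m\in M_U$. There are $v,v'$ with $w_v(m)\geq0\geq w_{v'}(m)$. We may assume that their restrictions to $F_U$ are distinct: otherwise, any valuation with a different restriction can replace one of them. By Lemma \ref{lem:approx}, and since $\ell\geq3$, there is $y\in M_U^\times$ with $w_v(y)>0>w_{v'}(y)$ such that neither $\db^U_v$ nor $\db^U_{v'}$ vanishes on $y$ or on $my$. Then $y$ and $my$ have visible zeros at $v$, and their inverses have visible zeros at $v'$. So $y$ and $my$ are mobile.
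\end{proof}

Given finitely many $g_i\in\GL_2(\Oc)$ and finitely many curve fields $E_j$, consider the set of $y\in\Pp^1(\Lb)$ such that every $g_iy$ is mobile and $E_{g_iy}\neq E_j$ for all $i,j$. We call such a set {\bf generic}, and we say that a statement holds for {\bf generic $y$} if it holds on a generic set. Finite intersections and $\GL_2(\Oc)$-translates of generic sets contain generic sets. We always include the identity among the $g_i$.

\begin{lemma}\label{lem:generic}
Generic sets are non-empty.
\end{lemma}

\begin{proof}
Choose a level $U$ which fixes the entries of the $g_i$. For almost all $v$, every $g_i$ is invertible over the valuation ring of $w_v$, and $v$ is horizontal for every $E_j$. For each $i$, choose two such valuations $v_i,v_i'$, all with distinct restrictions to $F_U$. By Lemma \ref{lem:approx}, there is $y$ such that $g_iy$ has a visible zero at $v_i$ and $1-g_iy$ has a visible zero at $v_i'$. Then $g_iy$ is mobile. Also $v_i$ is not horizontal for $E_{g_iy}$, so $E_{g_iy}\neq E_j$.
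\end{proof}

\subsection{The Multiplicative Structure}

\begin{lemma}\label{lem:f}
There are $\lambda\in\Q_\ell^\times$ and a homomorphism $f:\Oc^\times\to\Kb^\times/k^\times$ such that $\delta(m)=\lambda\dv f(m)$ for all $m\in\Oc^\times$. It is trivial on $1+\mf$, and $f(u)\in E_u^\times/k^\times$ for mobile $u$.
\end{lemma}

\begin{proof}
Let $x$ be mobile. For generic $y$, the elements $y$ and $x/y$ are mobile, and their curve fields differ from $E_x$. These two curve fields also differ from each other. Otherwise $\delta(x)$ would be vertical for both $E_x$ and $E_y$, contrary to Lemma \ref{lem:web}(1). By Lemma \ref{lem:web}(2), there is $\lambda$ with $\delta(x)\in\lambda\dv E_x^\times$ and $\delta(y)\in\lambda\dv E_y^\times$.

Either of these two conditions determines $\lambda$ modulo $\Q^\times$. Using a common $y$ for two given mobile elements, we see that one $\lambda$ works for all of them. Now use Lemma \ref{lem:ring} and the injectivity of $\dv$ on $\Kb^\times/k^\times$.
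\end{proof}

\subsection{Slopes}

Suppose that $a,b\in\Kb^\times$ generate a field of transcendence degree $1$ over $k$. The space $\Omega^1_{k(a,b)|k}$ is one-dimensional, and it is spanned by $\dlog a$ and $\dlog b$. Computing in this space, we define the {\bf slope}
\[ \slope(a,b)=\frac{\dlog b}{\dlog b-\dlog a}\in\Pp^1(\Kb). \]
It depends only on the classes of $a$ and $b$ modulo $k^\times$, and it commutes with the automorphisms of $\Kb$ which preserve $k$. One has
\[ \slope(b,a)=1-\slope(a,b),\qquad\slope(1/a,b/a)=1/\slope(a,b),\qquad\slope(t,1-t)=t. \]
Moreover, for $r\in\Q^\times$,
\begin{equation}\label{eq:power}
\slope(a^r,b^r)=\Frob^{\,n}\slope(a,b),
\end{equation}
where $n$ is the $p$-adic order of $r$ in characteristic $p>0$, and $n=0$ in characteristic zero. Indeed, if $r$ is an integer invertible in $k$, then $k(a,b)$ is separable over $k(a^r,b^r)$; and the case $r=p$ follows by transport of structure.

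For mobile $u$, we define
\[ \pi(u):=\slope(f(u),f(1-u)). \]
This map commutes with $\mathfrak S$, and it takes the same value on mobile elements which are congruent modulo $\mf$. In characteristic $p$ we cannot yet exclude the values $0,1,\infty$. So in what follows, a product in $\Pp^1(\Kb)$ is called {\bf defined} unless it is $0\cdot\infty$ or $\infty\cdot0$.

\begin{lemma}\label{lem:five}
Let $x$ be mobile. For generic $y$, the element $xy$ is mobile, and $\pi(xy)=\pi(x)\pi(y)$ whenever the right-hand side is defined.
\end{lemma}

\begin{proof}
It is equivalent to prove the corresponding statement for $x/y$. For generic $y$, the four elements
\[ x,\qquad y,\qquad x/y,\qquad(1-x)/(1-y) \]
are mobile, and $E_x\neq E_y$. In particular $x-y\in\Oc^\times$. Let $F_0$ be generated over $k$ by representatives of $f(x)$, $f(1-x)$, $f(y)$, $f(1-y)$ and $f(x-y)$. It has transcendence degree $2$. So the logarithmic differentials $\alpha,\alpha',\beta,\beta',\gamma$ of these five functions span the two-dimensional space $\Omega^1_{F_0|k}$. The four mobile elements give four linearly dependent pairs
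\[ (\alpha,\alpha'),\qquad(\beta,\beta'),\qquad(\alpha-\beta,\gamma-\beta),\qquad(\alpha'-\beta',\gamma-\beta'). \]
If such a pair is not $(0,0)$, then the corresponding slope can be computed from it.

None of the first three pairs is $(0,0)$. Indeed, if $\alpha=\alpha'=0$, then the other three pairs give $\beta\wedge\beta'=\beta\wedge\gamma=\beta'\wedge\gamma=0$. The case $\beta=\beta'=0$ is similar. If $\alpha=\beta=\gamma$, we get $\alpha\wedge\alpha'=\alpha\wedge\beta'=\alpha'\wedge\beta'=0$. In each case the five forms fail to span.

Write $(\alpha,\alpha')=(a\omega,a'\omega)$ and $(\beta,\beta')=(b\omega',b'\omega')$. Then
\[ \pi(x)=\frac{a'}{a'-a},\qquad\pi(y)=\frac{b'}{b'-b},\qquad\pi(x/y)=\frac{\gamma-\beta}{\gamma-\alpha}. \]
Suppose that $\omega$ and $\omega'$ are dependent. Then $\gamma$ is not on their line, so the last two pairs give $\alpha=\beta$ and $\alpha'=\beta'$. Hence $\pi(x)=\pi(y)$ and $\pi(x/y)=1$, as required.

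Otherwise write $\gamma=s\omega+t\omega'$. The last two pairs give $at+bs=ab$ and $a't+b's=a'b'$. With $\Delta=a'b-ab'$, it follows that $\Delta s=aa'(b-b')$ and $\Delta t=bb'(a'-a)$. Therefore
\[ b'(a'-a)(\gamma-\beta)-a'(b'-b)(\gamma-\alpha)=\Delta\gamma-a'(b-b')\alpha-b'(a'-a)\beta=0. \]
This says that $\pi(x/y)=\pi(x)/\pi(y)$ whenever the right-hand side is defined.
\end{proof}

\subsection{Constructing the Place}

Call a mobile element $y$ {\bf regular} if $\pi(y)\in\Kb^\times$. Every generic set contains regular elements. Indeed, it contains a whole $\mathfrak S$-orbit by Lemma \ref{lem:generic}, and no $\mathfrak S$-orbit in $\Pp^1(\Kb)$ is contained in $\{0,\infty\}$.

\begin{lemma}\label{lem:extend}
The map $\pi$ extends to a map $\Lb\to\Pp^1(\Kb)$ such that $\pi(mm')=\pi(m)\pi(m')$ whenever the right-hand side is defined. It equals $0$ on $\mf$, $1$ on $1+\mf$, and $\infty$ outside $\Oc$.
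\end{lemma}

\begin{proof}
Let $m\in\Oc^\times$, and choose a regular $x$ with $mx$ mobile. For generic regular $y$, two applications of Lemma \ref{lem:five} give
\[ \pi(mx)\pi(y)=\pi(mxy)=\pi(x)\pi(my). \]
So $\pi(my)/\pi(y)$ is constant for generic regular $y$, and we define $\pi(m)$ to be this constant. By Lemma \ref{lem:five}, this agrees with the earlier definition when $m$ is mobile. It equals $1$ when $m\in1+\mf$.

Let $m,m'\in\Oc^\times$ be such that $\pi(m)\pi(m')$ is defined. Choose a generic regular $x$, and then a generic regular $y$. We get
\[ \pi(mm')\pi(x)\pi(y)=\pi(mm'x)\pi(y)=\pi(mm'xy)=\pi(mx)\pi(m'y)=\pi(m)\pi(m')\pi(x)\pi(y). \]
So $\pi$ is multiplicative on $\Oc^\times$. This persists when we put $\pi=0$ on $\mf$ and $\pi=\infty$ outside $\Oc$.
\end{proof}

It follows formally that $\pi(1/m)=1/\pi(m)$, and that $\pi$ sends roots of unity to roots of unity.

\begin{proposition}\label{prop:place}
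The map $\pi$ is a place.
\end{proposition}

\begin{proof}
\emph{Step (1): There is $m_0$ with $\pi(m_0)\notin\{0,1,\infty\}$.}
Suppose not. Choose $r\in\Lb$ with $r(1-r)=1$. Then $r$, $1-r$ and $-1$ are roots of unity, so $\pi$ sends them to $1$. Choose a regular $y$ such that $ry$ and $z=r(y-1)/(1-r)$ are mobile. Then $\pi(y)=\pi(ry)=1$, so $\pi(1-y)=\pi(1-ry)=0$. Hence $\pi(z)=0$ and $\pi(1-z)=1$. But $1-ry=(1-r)(1-z)$, which gives $\pi(1-ry)=1$. This is a contradiction.

\vskip 5pt
\noindent\emph{Step (2): If $\pi(r)\neq\infty$, then $\pi(1-r)=1-\pi(r)$.}
This is clear if $r$ or $1-r$ lies in $\mf$, so assume that both are units. Then
\[ y\mapsto z=\frac{r(1-y)}{1-ry} \]
is given by an element of $\GL_2(\Oc)$. Choose a regular $y$ such that $ry$ and $z$ are mobile and $\pi(r)\pi(y)\neq1$. This is possible because we can arrange that both $y$ and $m_0y$ satisfy the other requirements, and they have different values. Put $\rho=\pi(r)$ and $\theta=\pi(y)$. Then $\pi(1-ry)=1-\rho\theta\in\Kb^\times$, and $\pi(z)=\rho(1-\theta)/(1-\rho\theta)$. As $1-r=(1-ry)(1-z)$, we get
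\[ \pi(1-r)=(1-\rho\theta)-\rho(1-\theta)=1-\rho. \]

\noindent\emph{Step (3): Additivity.}
Applying $\pi$ to $1-m_0=(-1)\cdot m_0\cdot(1-1/m_0)$ gives $\pi(-1)=-1$. Let $a,b\in\Lb^\times$ have finite values. By symmetry we may assume that $\pi(b/a)\neq\infty$. Then
\[ \pi(a+b)=\pi(a)(1+\pi(b/a))=\pi(a)+\pi(b). \]
So $\pi^{-1}(\Kb)$ is a valuation ring on which $\pi$ is a ring homomorphism, and $\pi$ vanishes on its maximal ideal.
\end{proof}

\subsection{Concluding the Proof of Theorem \ref{thm:A}}

It remains to prove equivariance and uniqueness.

\vskip 5pt
\noindent\emph{Equivariance.}
The group $G_K$ normalizes $G$ and preserves $k$. So it acts on $\Hb$, on $\Vc$, on divisors, and on the set of levels. Each of the two Kummer maps is equivariant up to the cyclotomic character of its own field. Hence
\[ \delta(gm)=\varepsilon(g)\cdot g\delta(m)\qquad(g\in G_K,\ m\in\Lb^\times), \]
where $\varepsilon:G_K\to\Z_\ell^\times$ is the quotient of the two cyclotomic characters. The same relation holds modulo $\ell$ at each level. So $G_K$ preserves the set of mobile elements. By Lemma \ref{lem:ring}, it preserves $\Oc^\times$, and therefore also $\Oc$ and $\mf$.

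For $m\in\Oc^\times$, we have $\dv f(gm)=\varepsilon(g)\dv gf(m)$. Taking $m$ mobile shows that $\varepsilon(g)\in\Q$. The image of $\varepsilon$ is thus a countable compact group. It is therefore finite, and so $\varepsilon(g)=\pm1$. By \eqref{eq:power}, we get $\pi(gu)=g\pi(u)$ for mobile $u$. Every unit of $\Oc$ is the quotient of a mobile element by a regular one. So $\pi$ is equivariant.

\vskip 5pt
\noindent\emph{Uniqueness.}
Let $\pi'$ be another equivariant place. It is bijective on $\ell$-power roots of unity, and it takes compatible systems of $\ell$-power roots to compatible systems. So there is $\lambda'\in\Z_\ell^\times$ with
\[ \delta(m)=\lambda'\dv\pi'(m)\qquad\text{whenever }\pi'(m)\in\Kb^\times. \]
Let $u$ be mobile. If $\pi'(u)\in\{0,1,\infty\}$, then $\pi'$ sends one of the mobile elements $1-u$, $u$, $1-1/u$ to $1$, and $\delta$ vanishes on that element. This is impossible. Hence $\pi'(\Oc^\times)\subset\Kb^\times$.

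Comparing with Lemma \ref{lem:f}, we see that $r=\lambda'/\lambda$ is rational, and that $f(m)=\pi'(m)^r$ modulo $k^\times$ for all $m\in\Oc^\times$. By \eqref{eq:power}, there is an integer $n$ such that
\[ \pi(u)=\slope\big(\pi'(u)^r,(1-\pi'(u))^r\big)=\Frob^{\,n}\pi'(u) \]
for all mobile $u$. So the places $\pi$ and $\Frob^{\,n}\circ\pi'$ agree on $\Oc^\times$. In particular they agree on $1+\mf$, hence on $\mf$, and hence everywhere. This proves Theorem \ref{thm:A}. \qed

\section{Concluding the Proofs of Theorems \ref{thm:B} and \ref{thm:C}}\label{sec:final}

\subsection{Proof of Theorem \ref{thm:C}}

Let $\Phi:G_K\to G_L$ be an isomorphism. Theorem \ref{thm:A} gives a $\Phi$-equivariant place $\sigma$ from $\Lb$ to $\Kb$, and a $\Phi^{-1}$-equivariant place $\sigma'$ from $\Kb$ to $\Lb$. The composite $\sigma\circ\sigma'$ is equivariant for the identity of $G_K$. By uniqueness, it is a power of Frobenius. So $\sigma'$ is finite everywhere and $\sigma$ is surjective. By symmetry, $\sigma$ is finite everywhere too. Hence $\sigma$ is an isomorphism of fields, and it maps $L^i$ onto $K^i$ by equivariance. Its uniqueness is part of Theorem \ref{thm:A}. \qed

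\subsection{Proof of Theorem \ref{thm:B}}

\emph{Proof of (1):}
Let $\pi$ be the place attached to an isomorphism $G_K\cong G_L$, and let $w$ be its valuation. Since $w$ is invariant under $G_L$, its restriction to $L^i$ is henselian. Its inertia group is a closed normal prosolvable subgroup of $G_K$.

The field $K$ is Hilbertian. By Weissauer's theorem \cite[Theorem 13.9.1]{FJ08}, every non-trivial closed normal subgroup of $G_K$ has an open subgroup which is the absolute Galois group of a Hilbertian field. That subgroup surjects onto the symmetric group on five letters, so it is not prosolvable. Hence the inertia group of $w$ is trivial.

It follows that every finite extension of $L^i$ has degree equal to its residue degree. So $w$ is defectless on $L^i$, and $wL^i=w\Lb$ is divisible. The place $\pi$ identifies the residue field of $\Lb$ with an algebraically closed subfield $\Kb_1\subset\Kb$, on which $G_K$ acts faithfully. The residue field of $L^i$ is identified with the fixed field $K_1=\Kb_1\cap K^i$. This proves (1).

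\vskip 5pt
\noindent\emph{Proof of (2):}
We show that $\Kb_1=\Kb$. Let $\mathbb F\subset\Kb$ be the algebraic closure of the prime field, and let $n$ be the transcendence degree of $\Kb$ over $\mathbb F$. Suppose that $\Kb_1\neq\Kb$. Then both $\Kb_1$ and the field $k$ of \S\ref{sec:notation} have transcendence degree $<n$.

Choose transcendence bases of these two fields over $\mathbb F$. Choose a normal projective $\mathbb F$-variety $W$ of dimension $n$, with function field in $\Kb$, on which the two bases define surjective morphisms to projective spaces. All fibres of these morphisms have positive dimension. So an ample prime divisor of $W$ surjects onto both projective spaces. Its valuation extends to some $v\in\Vc$ which is trivial on $\Kb_1$. Thus $\Kb_1$ embeds in the residue field of $v$, and the non-trivial group $I_v$ acts trivially on $\Kb_1$. This contradicts faithfulness.

Conversely, a divisible-tame valuation on $L^i$ with residue field $K^i$ has trivial inertia group, so it induces an isomorphism $G_L\cong G_K$.

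\vskip 5pt
\noindent\emph{Proof of (3):}
Let $\tau$ be the transcendence degree of $K$ over its prime field. As $\tau$ is infinite, we have $|K|=\tau$, and we can list the finite Galois extensions of $K$ as $(N_\nu)_{\nu<\tau}$. Fix $x\in K$ which is transcendental over the prime field. We choose generators $\theta_\nu$ of the extensions $N_\nu|K$ by transfinite induction.

Write $N_\nu=K(\theta)$ and $d=[N_\nu:K]$. Let $B_\nu$ be the field generated by $x$, the conjugates of $\theta$, and the coefficients of the minimal polynomials of all earlier $\theta_\mu$. It has transcendence degree $<\tau$. Choose $c_0,\ldots,c_{d-1}\in K$ algebraically independent over $B_\nu$, and put $\theta_\nu=\sum_jc_j\theta^j$. The $d$ images of $\theta_\nu$ under the Galois group are obtained from the $c_j$ by an invertible Vandermonde matrix over $B_\nu$. So they are algebraically independent over $B_\nu$. Hence $\theta_\nu$ generates $N_\nu$, and the $d$ non-leading coefficients of its minimal polynomial are algebraically independent over $B_\nu$.

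Let $L$ be the relative algebraic closure in $K^i$ of the field generated by all these coefficients. Then $x$ is transcendental over $L$, so $\Lb\neq\Kb$. The restriction $G_K\to G_L$ is surjective, because $L$ is perfect and relatively algebraically closed in $K^i$. It is injective, because $\Lb$ contains every $\theta_\nu$.

Suppose that $L$ had a divisible-tame valuation with residue field isomorphic to $K^i$. This would give an isomorphism $\Psi:G_K\to G_L$ and a \emph{surjective} $\Psi$-equivariant place from $\Lb$ to $\Kb$. Identify $G_L$ with $G_K$ by restriction. By Theorem \ref{thm:C}, the automorphism $\Psi$ of $G_K$ is induced by an automorphism $\sigma$ of $\Kb$. Then $\sigma|_{\Lb}$ is a $\Psi$-equivariant place which is not surjective. This contradicts the uniqueness in Theorem \ref{thm:A}. \qed

\begin{thebibliography}{OAI26b}

\bibitem[Bog91]{Bog91} F.~Bogomolov, \emph{On two conjectures in birational algebraic geometry}, Algebraic geometry and analytic geometry (Tokyo, 1990), Springer, 1991, 26--52.

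\bibitem[BPS16]{BPS16} F.~Bogomolov, A.~Pirutka and A.~Silberstein, \emph{Families of disjoint divisors on varieties}, Eur. J. Math. 2 (2016); arXiv:1504.05534.

\bibitem[BRT19]{BRT19} F.~Bogomolov, M.~Rovinsky and Y.~Tschinkel, \emph{Homomorphisms of multiplicative groups of fields preserving algebraic dependence}, Eur. J. Math. 5 (2019); arXiv:1709.00639.

\bibitem[BT08]{BT08} F.~Bogomolov and Y.~Tschinkel, \emph{Reconstruction of function fields}, Geom. Funct. Anal. 18 (2008), 400--462.

\bibitem[BT09]{BT09} F.~Bogomolov and Y.~Tschinkel, \emph{Milnor $K_2$ and function fields}, Surveys in Differential Geometry XIII, International Press, 2009.

\bibitem[CP21]{CP21} A.~Cadoret and A.~Pirutka, \emph{Reconstructing function fields from Milnor K-theory}, Algebra Number Theory 15 (2021), 2261--2288.

\bibitem[Efr95]{Efr95} I.~Efrat, \emph{A Galois-theoretic characterization of $p$-adically closed fields}, Israel J. Math. 91 (1995), 273--284.

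\bibitem[Efr00]{Efr00} I.~Efrat, \emph{Recovering higher global and local fields from Galois groups -- an algebraic approach}, Geom. Topol. Monogr. 3 (2000), 273--279.

\bibitem[EnK98]{EnK98} A.~J.~Engler and J.~Koenigsmann, \emph{Abelian subgroups of pro-$p$ Galois groups}, Trans. Amer. Math. Soc. 350 (1998), 2473--2485.

\bibitem[EP05]{EP05} A.~J.~Engler and A.~Prestel, \emph{Valued fields}, Springer, 2005.

\bibitem[EsK21]{EsK21} H.~Esnault and M.~Kerz, \emph{\'Etale cohomology of rank one $\ell$-adic local systems in positive characteristic}, Selecta Math. 27 (2021); arXiv:1908.08291.

\bibitem[FJ08]{FJ08} M.~Fried and M.~Jarden, \emph{Field arithmetic}, 3rd ed., Springer, 2008.

\bibitem[GKS26]{GKS26} L.~Gitin, J.~Koenigsmann and B.~Stock, \emph{The Galois characterisation of $p$-adically closed fields -- A modern perspective}, arXiv:2602.08095.

\bibitem[Koe95]{Koe95} J.~Koenigsmann, \emph{From $p$-rigid elements to valuations (with a Galois-characterization of $p$-adic fields)}, J. Reine Angew. Math. 465 (1995), 165--182.

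\bibitem[Moc99]{Moc99} S.~Mochizuki, \emph{The local pro-$p$ anabelian geometry of curves}, Invent. Math. 138 (1999), 319--423.

\bibitem[OAI26a]{OAI26a} OpenAI, \emph{The Bogomolov-Pop reconstruction theorem}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[OAI26b]{OAI26b} OpenAI, \emph{Reconstruction of function fields from mod-$\ell$ Milnor K-theory}, preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem[Pop94]{Pop94} F.~Pop, \emph{On Grothendieck's conjecture of birational anabelian geometry}, Ann. of Math. 139 (1994), 145--182.

\bibitem[Pop12]{Pop12} F.~Pop, \emph{On the birational anabelian program initiated by Bogomolov I}, Invent. Math. 187 (2012), 511--533.

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Sil12]{Sil12} A.~Silberstein, \emph{Anabelian intersection theory I: The conjecture of Bogomolov-Pop and applications}, arXiv:1211.4608.

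\bibitem[Sza04]{Sza04} T.~Szamuely, \emph{Groupes de Galois de corps de type fini (d'apr\`es Pop)}, Ast\'erisque 294 (2004), 403--431.

\bibitem[Top18]{Top18} A.~Topaz, \emph{The Galois action on geometric lattices and the mod-$\ell$ I/OM}, Invent. Math. 213 (2018), 371--459.

\bibitem[Tot00]{Tot00} B.~Totaro, \emph{The topology of smooth divisors and the arithmetic of abelian varieties}, Michigan Math. J. 48 (2000), 611--624.

\end{thebibliography}

\end{document}
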